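\documentclass{amsart}

\usepackage{amsmath,amssymb}

\newcommand\bZ{\mathbb Z}
\newcommand\bQ{\mathbb Q}
\newcommand\bC{\mathbb C}
\newcommand\bF{\mathbb F}
\newcommand\bG{\mathbb G}
\newcommand\Qb{\overline{\mathbb Q}}
\newcommand\fs{\mathfrak s}
\newcommand\fsl{\mathfrak{sl}}
\newcommand\et{\mathrm{\acute et}}
\newcommand\rII{\mathrm{II}}

\DeclareMathOperator{\Km}{Km}
\DeclareMathOperator{\Ino}{Ino}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\CSpin}{CSpin}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
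\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[K3 surfaces with one bad prime]
{On K3 surfaces over $\bQ$ with one prime of bad reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $17$ is the smallest prime $p$ for which some K3 surface over $\bQ$
is semistable at $p$ and has good reduction elsewhere.
If one asks only that the cohomology be unramified outside $p$, the smallest prime is $11$.
In that case there are exactly six surfaces.
All of them have Shioda--Inose structures of product type, and none has good reduction at $2$.
The proofs use a descent of the Kuga--Satake variety to $\bQ$ which creates no new ramification.
This descent applies to hyperk\"ahler varieties as well.
\end{abstract}

\maketitle

\section*{Introduction}

The N\'eron--Ogg--\v Safarevi\v c criterion turns the search for abelian varieties
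with prescribed bad primes into a question on Galois representations.
Ito and Matsumoto \cite{Matsumoto} proved local criteria of this kind for Kummer surfaces
and for K3 surfaces with Shioda--Inose structures of product type,
and the local theory was developed further in \cite{LM,CLL}.
This paper concerns the global question: which K3 surfaces over $\bQ$ have a given set of bad primes?

Such surfaces are finite in number (Andr\'e \cite{Andre}, She \cite{She}, Takamatsu \cite{Takamatsu}),
but the proofs give no list.
If the set is empty there are none, by Fontaine \cite{Fontaine} and Abrashkin \cite{Abrashkin90}.
Abrashkin \cite{Abrashkin13} also excluded semistable reduction at $3$ with good reduction elsewhere.
For abelian varieties more is known,
through the work of Brumer--Kramer \cite{BK}, Schoof \cite{Schoof} and Campagna--Goodman \cite{CG}.
In particular, $11$ is the smallest prime that is the only bad prime of a semistable abelian variety.

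We use the following terminology.
For a prime $q$, let $D_q \supset I_q \supset P_q$ be a decomposition group in $G_\bQ$
and its inertia and wild inertia subgroups.
A smooth projective variety $X$ over $\bQ$ has \emph{good reduction} at $q$
if $X_{\bQ_q}$ extends to a smooth proper algebraic space over $\bZ_q$.
We call $X$ \emph{unramified}, \emph{semistable} or \emph{tame} at $q$ if,
on $H^2_\et(X_{\Qb}, \bQ_l)$ for all $l \neq q$, respectively
$I_q$ acts trivially, $I_q$ acts unipotently, or $P_q$ acts trivially.
Good reduction implies unramifiedness, and the existence of a semistable model implies semistability.
For abelian varieties we use the same words, with $H^1$ in place of $H^2$.

\begin{theorem} \label{thm:17}
Let $p \leq 19$ be a prime.
There exists a K3 surface over $\bQ$ which is semistable at $p$ and has good reduction at all other primes
if and only if $p = 17$.
\end{theorem}

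The answer thus differs from the one for abelian varieties.
The difference is explained by the following classification, whose hypotheses involve only the cohomology.

\begin{theorem} \label{thm:six}
Consider K3 surfaces over $\bQ$ which are semistable at $p$ and unramified at all other primes.
\begin{enumerate}
 \item For $p = 2, 3, 5, 7, 13$ there are none.
 \item For each of $p = 11$ and $p = 19$ there are exactly six, up to isomorphism over $\bQ$.
  Over $\Qb$ they are the Inose surfaces of the six unordered pairs
  of (possibly equal) elliptic curves of conductor $p$.
 \item None of the surfaces in {\rm (2)} has good reduction at $2$.
\end{enumerate}
\end{theorem}

There is a similar statement for tame ramification.

\begin{theorem} \label{thm:tame}
For $p = 2, 3, 5$, no K3 surface over $\bQ$ is tame at $p$ and unramified elsewhere.
There is a K3 surface over $\bQ$ which is tame at $7$ and has good reduction elsewhere.
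\end{theorem}

These results rest on a passage to abelian varieties.
The Kuga--Satake variety is a priori defined only over some number field,
whereas the theorems on abelian varieties are specific to $\bQ$.
A Weil restriction descends it to $\bQ$, but may add bad primes.
We show that these can be avoided.

\begin{theorem} \label{thm:descent}
Let $X$ be a K3 surface over $\bQ$,
or a hyperk\"ahler variety over $\bQ$ with $b_2 \geq 4$ which is semistable at every prime.
Let $A$ be its Kuga--Satake variety with respect to a polarization.
Then there is an abelian variety $B$ over $\bQ$ with the following properties.
\begin{enumerate}
 \item Every simple factor of $A_{\Qb}$ is isogenous to a factor of $B_{\Qb}$.
 \item At every prime at which $X$ is unramified (resp.\ semistable, resp.\ tame), so is $B$.
\end{enumerate}
\end{theorem}

\begin{corollary} \label{cor:HK}
Let $X$ be a K3 surface or a hyperk\"ahler variety with $b_2 \geq 4$ over $\bQ$,
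semistable at $p$ and unramified elsewhere.
Then $p \neq 2,3,5,7,13$.
If $p = 11$ or $19$, then the transcendental part of $H^2(X(\bC), \bQ(1))$
is isomorphic to the Hodge structure of trace-zero endomorphisms of $H_1(X_0(p)(\bC), \bQ)$,
and so $X_{\Qb}$ has Picard number $b_2 - 3$.
\end{corollary}

The idea of descending an abelian variety by Tate's lifting theorem is due to Ribet \cite{Ribet},
and Patrikis \cite{Patrikis} applied it to Kuga--Satake varieties.
What we need in addition is control of the ramification of the whole abelian variety at every prime.
The obstruction behind Theorem~\ref{thm:six}~(3), a $(-2)$-class sent to its negative by Galois,
was found by Liedtke--Matsumoto \cite{LM} and studied systematically by Chiarellotto--Lazda--Liedtke \cite{CLL}.

We prove no new local criterion for general K3 surfaces.
Our classification is confined to small primes, because it uses the classification of abelian varieties.
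The case $p = 19$, and only this case, depends on the recent preprint \cite{CG}.

\medskip

Section~\ref{sec:prelim} collects lemmas and known results.
Theorem~\ref{thm:descent} and Corollary~\ref{cor:HK} are proved in section~\ref{sec:descent},
Theorem~\ref{thm:six} in section~\ref{sec:six},
and Theorems \ref{thm:17} and \ref{thm:tame} in section~\ref{sec:examples}.

\section{Preliminaries} \label{sec:prelim}

\subsection{Galois representations}

\begin{lemma} \label{lem:char}
Let $\Gamma$ be $I_q$ or $P_q$, and let $c$ be a continuous character of $\Gamma$ of finite order
which is invariant under conjugation by $D_q$.
Then $c$ is the restriction of a finite order character of $G_\bQ$ unramified at all primes other than $q$.
\end{lemma}

\begin{proof}
We first extend $c$ to a finite order character of $D_q$.
If $\Gamma = I_q$, the obstruction lies in $H^2(\widehat\bZ, \bQ/\bZ) = 0$.
If $\Gamma = P_q$, then $c$ has $q$-power order and the obstruction lies in $H^2(D_q/P_q, \bQ_q/\bZ_q)$.
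This group vanishes, because a Sylow $q$-subgroup of $D_q/P_q$ is isomorphic to $\bZ_q$.
By the local Kronecker--Weber theorem,
the extension agrees on $I_q$ with a Dirichlet character of $q$-power conductor.
\end{proof}

\begin{lemma} \label{lem:constituent}
Let $B$ be a simple abelian variety over $\bQ$,
let $W$ be an irreducible constituent of $H^1_\et(B_{\Qb}, \Qb_l)$, and let $q \neq l$.
If $I_q$ acts trivially (resp.\ $I_q$ acts unipotently, resp.\ $P_q$ acts trivially) on $W$,
then $B$ is unramified (resp.\ semistable, resp.\ tame) at $q$.
\end{lemma}

\begin{proof}
Put $H = H^1_\et(B_{\Qb}, \Qb_l)$ and let $L$ be the center of $\End(B) \otimes \bQ$, a number field.
We have $H = \bigoplus_\iota H_\iota$, where $\iota$ runs over the embeddings $L \to \Qb_l$.
The spaces $H_\iota$ have a common dimension $d$, and each is isotypic by Faltings' theorem \cite{Faltings}.
Let $H_{\iota_0}$ be the one containing $W$.

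Let $\sigma \in I_q$. We have $\Tr(\sigma e \mid H) \in \bQ$ for every $e \in L$.
Indeed, take a finite Galois extension of $\bQ_q$ over which $B$ is semistable.
Both $\sigma$ and $e$ act on the semi-abelian special fibers of $B$ and of its dual.
The graded pieces of the weight filtration on $H$ come from the abelian part
and from the character groups of the toric parts \cite[Expos\'e IX, \S\S 2--4]{SGA7},
and on each of these the trace is rational.
Since the trace form of $L$ is nondegenerate,
there is $t \in L$ with $\Tr(\sigma \mid H_\iota) = \iota(t)$ for all $\iota$.

If $\sigma$ is unipotent on $W$, then $t = d$, and hence $\Tr(\sigma \mid H) = \dim H$.
The eigenvalues of $\sigma$ are roots of unity, so $\sigma$ is unipotent on $H$.
This proves the semistable case.
It also proves the tame case, because $P_q$ acts through a finite group.

Suppose finally that $I_q$ acts trivially on $W$. We already know that $B$ is semistable at $q$.
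The subspace $\sum_{\sigma \in I_q} (\sigma - 1) H$ is then isomorphic to $Y \otimes \Qb_l$,
where $Y$ is the character group of the toric part of the reduction of the dual of $B$.
It is therefore free over $L \otimes \Qb_l$.
Its $\iota_0$-component is zero, so it is zero.
For abelian varieties all three conditions are independent of $l \neq q$, and the lemma follows.
\end{proof}

\subsection{K3 surfaces and Kuga--Satake varieties} \label{subsec:KS}

Let $X$ be a K3 surface, or a hyperk\"ahler variety with $b_2 \geq 4$, over $\bQ$.
Choose an ample class $\eta$ defined over $\bQ$.
Let $V \subset H^2(X(\bC), \bQ(1))$ be the primitive part, with the form $(x,y) \mapsto x \cdot y \cdot \eta^{\dim X - 2}$.
The group $G_\bQ$ acts on $V_l = V \otimes \bQ_l$ by isometries.

The Kuga--Satake variety $A$ is defined over $\Qb$ and has $H^1(A(\bC), \bQ) = C^+(V)$, the even Clifford algebra.
The Hodge structures on $V$ and on $H^1(A(\bC), \bQ)$ come from a single homomorphism to $\CSpin(V)$,
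which acts on $C^+(V)$ by left multiplication.
Moreover $V$ embeds in $\End H^1(A(\bC), \bQ)$ as a Hodge structure \cite{DeligneK3}.
By \cite{DMOS} and \cite{Andre}, the motive of $V$ is abelian,
and all Hodge tensors on such motives are absolutely Hodge.
We use two consequences of this.

\begin{enumerate}
 \item[(AH1)] There is a number field $F$, independent of $l$, over which $A$ is defined,
  such that $G_F$ acts on $V_l$ and on $H^1_\et(A_{\Qb}, \bQ_l)$
  through one homomorphism $r_l \colon G_F \to \CSpin(V_l)$.
 \item[(AH2)] Consider a tensor construction on $V$ and on the cohomology of abelian varieties over $\bQ$.
  The $l$-adic action of $G_\bQ$ preserves its $\bQ$-space of Hodge classes.
  The resulting action has finite image and is independent of $l$.
\end{enumerate}

For a K3 or abelian surface $X$ we write $T(X) \subset H^2(X(\bC), \bZ(1))$ for the transcendental lattice.
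A complex K3 surface of Picard number at least $12$
is determined by the Hodge isometry class of $T(X)$ (\cite[Corollary 2.10]{Morrison} and the Torelli theorem).
We write $U$ for the hyperbolic plane, and take root lattices to be negative definite.

Let $E \colon y^2 = x^3 + ax + b$ and $E' \colon y^2 = x^3 + a'x + b'$ be elliptic curves over $\bQ$,
with discriminants $\Delta$ and $\Delta'$.
Their \emph{Inose surface} $\Ino(E,E')$ is the elliptic K3 surface
\[
 y^2 = x^3 - 3aa'x + \tfrac1{64} \bigl( \Delta t + 864\, bb' + \Delta' t^{-1} \bigr).
\]
It has fibers of type $\rII^*$ over $t = 0$ and $t = \infty$,
and $T(\Ino(E,E'))$ is Hodge isometric to $T(E \times E')$ (see \cite{SI,Shioda,KK}).

The next lemma provides the obstruction to good reduction at $2$.

\begin{lemma} \label{lem:F2}
Let $Y$ be a K3 surface over $\bF_2$, and let $l$ be an odd prime.
Suppose that $\NS(Y_{\overline\bF_2})$ contains a sublattice $U \oplus E_8^2$ fixed pointwise by the Frobenius $\phi$.
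Then the eigenvalues of $\phi$ on $H^2_\et(Y_{\overline\bF_2}, \bQ_l(1))$
cannot be $1$ (twenty times), $\zeta$, $\zeta^{-1}$ with $\zeta$ of order $2$ or $4$.
\end{lemma}

\begin{proof}
Suppose that they are.
By the Tate conjecture for K3 surfaces in characteristic $2$ (\cite{KMP}, see also \cite{IIK}),
the lattice $N = \NS(Y_{\overline\bF_2})$ has rank $22$.
By Artin and Rudakov--\v Safarevi\v c \cite{RS},
we have $N^\vee/N \cong (\bZ/2)^{2\sigma}$ with $\sigma \geq 1$, and $x^2 \in \bZ$ for all $x \in N^\vee$.

Write $N = U \oplus E_8^2 \oplus M$.
Then $M$ is even and negative definite of rank $4$, and has determinant $4$ or $16$.
In the second case $M^\vee = \frac12 M$,
and halving the form on $M$ would give an even unimodular definite lattice of rank $4$, which does not exist.
So $M$ has determinant $4$, and hence $M \cong D_4$.

One of $\phi$ and $\phi^2$ acts on $M$ as an involution $\psi$ whose $(-1)$-eigenspace has dimension $2$.
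The vectors of square $-2$ or $-4$ in $M$ form a root system of type $F_4$,
whose Weyl group is the full isometry group of $M$.
An involution in a Weyl group is a product of reflections in mutually orthogonal roots.
Hence $\psi$ negates two orthogonal vectors $u, v \in M$, each of square $-2$ or $-4$.

We claim that $\psi$ negates a vector $r \in M$ of square $-2$.
We may assume $u^2 = v^2 = -4$.
In the standard coordinates of $D_4$ we may take $u = 2e_1$, after applying an isometry.
Then $v = \pm 2e_j$ with $j \neq 1$, and $r = (u+v)/2$ has the required properties.

By Riemann--Roch, exactly one of $r$ and $-r$ is effective.
The Galois action preserves effectivity, which contradicts $\psi(r) = -r$.
\end{proof}

\subsection{Known results on abelian varieties and Kummer surfaces}

\begin{theorem} \label{thm:AV}
Let $B$ be a nonzero abelian variety over $\bQ$ with good reduction outside a prime $p$.
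\begin{enumerate}
 \item {\rm (\cite{BK}, \cite[Theorem 1.1]{Schoof})}
  If $B$ is semistable at $p$, then $p \neq 2,3,5,7,13$.
 \item {\rm (\cite[Theorem 1.2]{Schoof}, \cite[Theorem 5.9]{CG})}
  If $B$ is semistable at $p$ and $p = 11$ or $19$, then $B$ is isogenous to a power of the elliptic curve $X_0(p)$.
 \item {\rm (\cite[Theorem 1.3]{Schoof})}
  If $B$ is tame at $p$, then $p \geq 7$.
\end{enumerate}
\end{theorem}

Here tameness is equivalent to Schoof's condition
that $B$ become semistable over a tamely ramified extension.

\begin{theorem} \label{thm:Kummer}
Let $A$ be an abelian surface over $\bQ_q$ with good reduction.
The Kummer surface $\Km A$ extends to a smooth proper scheme over $\bZ_q$ in each of the following cases.
\begin{enumerate}
 \item {\rm (Ito, see \cite[Lemma 4.2]{Matsumoto})} The prime $q$ is odd.
 \item {\rm (Lazda--Skorobogatov \cite[Theorem 2]{LS})}
  We have $q = 2$, the reduction of $A$ is ordinary, and all points of $A[2]$ are defined over $\bQ_2$.
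\end{enumerate}
\end{theorem}

\section{Descent of the Kuga--Satake variety} \label{sec:descent}

In this section we prove Theorem~\ref{thm:descent} and Corollary~\ref{cor:HK}.
The proof of the theorem has four steps. We
\begin{enumerate}
 \item extend a finite twist of the spin representation from $G_F$ to $G_\bQ$,
 \item twist this extension so that it becomes crystalline at an auxiliary prime $l$,
 \item twist it so that at every other prime it ramifies no worse than $X$ does, and
 \item find it in the cohomology of an abelian variety over $\bQ$.
\end{enumerate}

Take $V$, $A$ and $F$ as in section~\ref{subsec:KS}.
Fix a prime $l$ which splits completely in $F$ and such that $A$ has good reduction at all places above $l$.

\medskip

Step (1).
If $\dim V$ is odd, as it is for a K3 surface, then $C^+(V) \otimes \Qb_l$ is a matrix algebra.
If $\dim V$ is even, it is a product of two matrix algebras,
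and an isometry of determinant $1$ preserves each factor.
In the even case $X$ is semistable at every prime by hypothesis.
The character $\det V_l$ is independent of $l$ by (AH2), so it is unramified at every prime and hence trivial.

In either case, let $S$ be a simple module of $C^+(V) \otimes \Qb_l$.
The action of $G_\bQ$ on $V_l$ induces an action on the algebra $\End S$, that is, a homomorphism
\[
 \bar\rho \colon G_\bQ \to \PGL(S).
\]
By (AH1), its restriction to $G_F$ lifts to the representation $\rho_A \colon G_F \to \GL(S)$ given by $r_l$.
The $G_F$-module $H^1_\et(A_{\Qb}, \Qb_l)$ is a sum of copies of these one or two representations $\rho_A$,
and each of them occurs.

Tate's theorem $H^2(G_\bQ, \bQ/\bZ) = 0$ implies that $\bar\rho$
has a continuous lift $\rho \colon G_\bQ \to \GL(S)$ (see \cite[Proposition 5.3]{Conrad} or \cite{Patrikis}).
Then
\begin{equation} \label{eq:twist}
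 \rho|_{G_F} = \rho_A \otimes \chi
\end{equation}
for a continuous character $\chi$ of $G_F$.

We can choose $\rho$ so that $\chi$ has finite order.
Indeed, the algebraic characters of $\CSpin(V)$ form a group of rank one.
So a positive power of $\det \rho_A$ is a power of $\det H^1_\et(A_{\Qb}, \bQ_l)$, and hence of the cyclotomic character.
By the Kronecker--Weber theorem, a positive power of any continuous $l$-adic character of $G_\bQ$, such as $\det\rho$,
factors through the cyclotomic quotient $G_\bQ \to \bZ_l$.
Taking determinants in \eqref{eq:twist},
we find that $\chi^m$ is the restriction of a character of this quotient for some $m \geq 1$.
A continuous character $\bZ_l \to \Qb_l^*$ has a continuous $m$-th root, and we twist $\rho$ by the inverse of such a root.

All further twists will be by characters of finite order, so $\chi$ remains of finite order.
In particular $\rho$ is semisimple (by \cite{Faltings}) and unramified at almost all primes.

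\medskip

Step (2).
We have $D_l \subset G_F$, because $l$ splits completely.
By Lemma~\ref{lem:char}, we can twist $\rho$ so that $\chi$ becomes trivial on $I_l$.
Then $\rho$ and $\rho_A$ agree on $I_l$, so $\rho$ is crystalline at $l$.

Since $\rho$ is a representation of $G_\bQ$, its restriction to $G_F$ is crystalline at \emph{every} place above $l$.
The same holds for $\rho_A$, and hence for $\chi \subset \rho_A^\vee \otimes \rho|_{G_F}$.
A crystalline character of finite order is unramified.
So $\chi$ is unramified at all places above $l$.

\medskip

Step (3).
Let $q \neq l$ be a prime at which $X$ is tame.
Put $\Gamma = I_q$ if $X$ is semistable at $q$, and $\Gamma = P_q$ otherwise.
Then $\bar\rho(\Gamma)$ lies in a unipotent algebraic subgroup $R$ of $\PGL(S)$.
We can take $R = 1$ if $X$ is unramified at $q$ or if $\Gamma = P_q$.

The inverse image of $R$ in $\GL(S)$ is the product of the scalars $\bG_m$ and a unipotent group isomorphic to $R$.
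Hence $\rho|_\Gamma = c \otimes u$, where $c$ is a character and $u$ is a unipotent representation,
which is trivial if $R = 1$.
The character $c = (\dim S)^{-1} \Tr \rho|_\Gamma$ is invariant under $D_q$.
It has finite order, because $\det\rho$ has finite order on $I_q$.
By Lemma~\ref{lem:char}, a twist ramified only at $q$ makes $c$ trivial.

Only finitely many primes $q$ require a twist.
These twists affect neither one another nor the conclusion of Step (2).
So we may assume, for every $q \neq l$, that $\rho$ is trivial on $I_q$, unipotent on $I_q$, or trivial on $P_q$
whenever $X$ is respectively unramified, semistable, or tame at $q$.

\medskip

Step (4).
Let $F'/F$ be the finite extension cut out by $\chi$.
By Step (2), the prime $l$ is unramified in $F'$.
So the Weil restriction $A' = \Res_{F'/\bQ} A_{F'}$ has good reduction at $l$.
The restriction $\rho|_{G_{F'}}$ is a summand of $H^1_\et(A_{\Qb}, \Qb_l)$,
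and therefore $\rho$ embeds in the induced representation $H^1_\et(A'_{\Qb}, \Qb_l)$.

For each irreducible constituent $W$ of $\rho$,
choose a $\bQ$-simple factor $B_W$ of $A'$ whose first cohomology contains $W$.
It has good reduction at $l$.
At the other primes it has property (2) of the theorem, by Step (3) and Lemma~\ref{lem:constituent}.

Let $B$ be the product of the $B_W$, over all $W$ and the one or two modules $S$.
Over a sufficiently large number field,
every irreducible constituent of $H^1_\et(A_{\Qb}, \Qb_l)$ occurs in $H^1_\et(B_{\Qb}, \Qb_l)$.
Faltings' theorem then gives property (1).
This proves Theorem~\ref{thm:descent}. \qed

\begin{proof}[Proof of Corollary~{\rm \ref{cor:HK}}]
The abelian variety $B$ of Theorem~\ref{thm:descent} is nonzero, is semistable at $p$, and has good reduction elsewhere.
The first assertion follows from Theorem~\ref{thm:AV}~(1).

If $p = 11$ or $19$, then by Theorem~\ref{thm:AV}~(2) the variety $A_{\Qb}$ is isogenous to a power of $X_0(p)$.
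This curve has no complex multiplication,
so the trace-zero endomorphisms of its first homology form an irreducible Hodge structure $\fs$.
Now $\End H^1(A(\bC), \bQ)$ is a sum of copies of $\bQ$ and $\fs$.
The transcendental part of $V$ is a nontrivial irreducible Hodge substructure of it, and so is isomorphic to $\fs$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:descent} allows any set of bad primes.
For example, Calegari \cite{Calegari} showed under the generalized Riemann hypothesis
that no nonzero semistable abelian variety over $\bQ$ has good reduction outside $\{2,3\}$, or outside $\{2,5\}$.
Under that hypothesis, the same therefore holds for K3 surfaces and for hyperk\"ahler varieties with $b_2 \geq 4$.
\end{remark}

\section{The six surfaces} \label{sec:six}

We prove Theorem~\ref{thm:six}.
Part (1) is contained in Corollary~\ref{cor:HK}.
For the rest, let $(p, \lambda)$ be $(11, 5)$ or $(19, 3)$. We
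\begin{enumerate}
 \item determine the Galois action on the cohomology of a surface as in the theorem,
 \item show that there are six possible transcendental lattices,
 \item show that each comes from exactly one surface over $\bQ$, and
 \item examine the reduction at $2$.
\end{enumerate}

We need the following facts from the tables \cite{Cremona}.
There are exactly three elliptic curves $E_{-1}, E_0, E_1$ of conductor $p$.
Here $E_0 = X_0(p)$ and $E_0[\lambda] \cong \mu_\lambda \oplus \bZ/\lambda$.
The curves $E_{\pm 1}$ are the quotients of $E_0$ by the two summands, and both have minimal discriminant $-p$.
The trace of Frobenius at $2$ is $-2$ if $p = 11$, and $0$ if $p = 19$.

Let $\Lambda = H_1(E_0(\bC), \bZ)$ and $\fs = \fsl(\Lambda) \otimes \bQ$.
The only Hodge endomorphisms of $\fs$ are the scalars.
A subscript $l$ denotes tensor product with $\bZ_l$, and $G_l \subset \GL(\Lambda_l)$ is the image of $G_\bQ$.

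For $l \neq \lambda$, the reduction of $G_l$ modulo $l$ is irreducible, since $E_0$ has no $l$-isogeny.
Its order is divisible by $l$, since the Tate parameter of $E_1$ at $p$ has valuation $1$.
Hence it contains $\SL_2(\bF_l)$ by \cite[Proposition 15]{Serre}.

\medskip

Step (1).
Let $X$ be a K3 surface over $\bQ$ which is semistable at $p$ and unramified elsewhere.
The group $G_\bQ$ acts on $\NS(X_{\Qb})$ through a finite quotient, and every inertia group acts unipotently.
By Minkowski's theorem the action is trivial.

By Corollary~\ref{cor:HK} there is a Hodge isomorphism $T(X) \otimes \bQ \cong \fs$, unique up to a scalar.
By (AH2) there is a character $\epsilon \colon G_\bQ \to \{\pm 1\}$
such that this isomorphism identifies the Galois modules $T(X) \otimes \bQ_l$ and $\fs_l \otimes \epsilon$ for all $l$.
For any prime $q$ and any $l \neq q$, the group $I_q$ acts unipotently on both $T(X) \otimes \bQ_l$ and $\fs_l$.
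So $\epsilon$ is unramified at every prime, and hence trivial.

Call a full lattice $T \subset \fs$, equipped with an even form $c \Tr(xy)$ with $c \in \bQ_{>0}$, \emph{admissible}
if for every $l$ the group $G_l$ preserves $T_l$ and acts trivially on $T_l^\vee/T_l$.
The intersection form on $T(X)$ is a positive multiple of $\Tr(xy)$,
because both are Hodge pairings of signature $(2,1)$.
The discriminant groups of $T(X)$ and $\NS(X_{\Qb})$ are isomorphic Galois modules.
Hence $T(X)$ is admissible.
For the same reasons, so is $T(E_a \times E_b)$ for all $a$ and $b$.

\medskip

Step (2).

\begin{proposition} \label{prop:lattices}
Every admissible lattice is Hodge isometric to exactly one of the six lattices
$T(E_a \times E_b)$, $-1 \leq a \leq b \leq 1$.
\end{proposition}

\begin{proof}
Let $T$ be admissible, with form $c\Tr(xy)$. We begin with an observation.
If $g \in G_l$ has finite order prime to $l$, there is an orthogonal decomposition $T_l = T_l^g \oplus T'$,
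and $g - 1$ is invertible on $T'^\vee$.
Since $g$ acts trivially on $T'^\vee/T'$, the lattice $T'$ is unimodular.

\smallskip

\emph{The case $l \neq 2, \lambda$.}
The representation $\fsl(\Lambda)/l$ is irreducible.
So every stable lattice in $\fs_l$ is a multiple of $\fsl(\Lambda_l)$.
This applies to $T_l$ and to $T_l^\vee$, and the action on their quotient is trivial only if they are equal.
Thus
\begin{equation} \label{eq:standard}
 T_l = t \cdot \fsl(\Lambda_l) \quad \text{for some $t \in \bQ_l^*$ with $ct^2 \in \bZ_l^*$.}
\end{equation}

\smallskip

\emph{The case $l = 2$.}
The group $G_2$ surjects onto $\GL_2(\bF_2)$ with pro-$2$ kernel.
It therefore contains an element $g$ of order $3$ and,
by the Frattini argument, an element $g'$ which conjugates $g$ to $g^{-1}$.
Identify $\Lambda_2$ with the unramified quadratic ring $\bZ_2[g]$,
and let $j \in \End(\Lambda_2)$ be the nontrivial automorphism of this ring.
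With $\theta = g - g^{-1}$, we have
\[
 \fsl(\Lambda_2) = \bZ_2 \theta \oplus \bZ_2[g]\, j .
\]
Here $\Tr(\theta^2) = -6$, and the trace form is unimodular on the second summand.

The $g$-stable lattices in $\bQ_2[g] j$ are the multiples of $\bZ_2[g] j$.
So $T_2 = \bZ_2 t'\theta \oplus t\, \bZ_2[g] j$ for some $t, t' \in \bQ_2^*$,
and $ct^2$ is a unit by the observation above.
The discriminant group of $T_2$ is thus $\bZ_2/(6ct'^2)$, and $g'$ acts on it by $-1$.
Hence it has order at most $2$.
As $T$ is even, it follows that $ct'^2$ is a unit.
So \eqref{eq:standard} holds for $l = 2$ as well.

\smallskip

\emph{The case $l = \lambda$.}
The group $G_\lambda$ is generated by a normal pro-$\lambda$ subgroup and an element $g$ of order $\lambda - 1$.
In a suitable basis $u_1, u_2$ of $\Lambda_\lambda$ we have $g = \diag(\xi, 1)$ with $\xi \neq 1$.
Let $e, h, f$ be the standard basis of $\fsl_2$, and put
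\[
 L_k = \bZ_\lambda \lambda^k u_1 \oplus \bZ_\lambda u_2 \qquad (k \in \bZ).
\]
The homothety classes of $G_\lambda$-stable lattices correspond to the three curves isogenous to $E_0$.
They are the classes of $L_{-1}, L_0, L_1$, and we number the curves so that $L_k$ corresponds to $E_k$.

The space $\bQ_\lambda e \oplus \bQ_\lambda f$ is a hyperbolic plane,
so a unimodular lattice in it is spanned by multiples of $e$ and $f$.
By the observation, there are $t \in \bQ_\lambda^*$ and $a, b \in \bZ$ such that
\begin{equation} \label{eq:lambda}
 T_\lambda = t \cdot \langle \lambda^a e,\ h,\ \lambda^{-b} f \rangle,
 \qquad ct^2 \in \lambda^{b-a} \bZ_\lambda^* .
\end{equation}
Integrality of the form gives $a \leq b$. Computing the dual lattice, we find
\[
 \bZ_\lambda + \lambda^{b-a} t^{-1} T_\lambda^\vee
 = \langle 1,\ h,\ \lambda^b e,\ \lambda^{-a} f \rangle
 = \End(L_a) \cap \End(L_b).
\]
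The group $G_\lambda$ normalizes this order.
It therefore permutes the homothety classes of lattices stable under the order.
These are the classes of $L_a, L_{a+1}, \dots, L_b$, and they form a path in the Bruhat--Tits tree.
The element $g$ fixes each vertex of the path, and so does any pro-$\lambda$ group acting on it, as $\lambda$ is odd.
Hence $G_\lambda$ fixes each vertex.
Being compact, it stabilizes $L_a$ and $L_b$. We conclude that $-1 \leq a \leq b \leq 1$.

\smallskip

\emph{Conclusion.}
Two admissible lattices with the same pair $(a,b)$ are homothetic at every prime, and hence homothetic over $\bQ$.
After rescaling we may assume that they coincide.
By \eqref{eq:standard} and \eqref{eq:lambda}, their constants $c$ then have the same valuation at every prime.
Being positive, they are equal.
Conversely, a Hodge isometry is a scalar on $\fs$, so it preserves $(a,b)$.

It remains to compute the pair of $T(E_a \times E_b)$ for $a \leq b$.
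Up to a scalar, its completion at $\lambda$ is
\[
 \Hom(L_a, L_b) \cap \fs_\lambda
 = \langle \lambda^b e,\ \lambda^{b-a} h,\ \lambda^{-a} f \rangle
 = \lambda^{b-a} \langle \lambda^a e,\ h,\ \lambda^{-b} f \rangle .
\]
So its pair is $(a,b)$.
\end{proof}

\medskip

Step (3).
By Proposition~\ref{prop:lattices}, a surface $X$ as in the theorem
is isomorphic over $\bC$, and hence over $\Qb$, to exactly one of the six surfaces $\Ino(E_a, E_b)$.

\emph{Uniqueness.}
Let $X$ and $X'$ be as in the theorem, and let $f \colon X_{\Qb} \to X'_{\Qb}$ be an isomorphism.
By Step (1), $f^*$ is Galois equivariant on the N\'eron--Severi groups, where both actions are trivial.
It is also equivariant on the transcendental parts, where it is a scalar on $\fs$.
So for $\sigma \in G_\bQ$ the automorphism $f^{-1} \circ \sigma(f)$ acts trivially on $H^2$.
In characteristic $0$ such an automorphism of a K3 surface is the identity.
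Hence $f$ is defined over $\bQ$.

\emph{Existence.}
Fix $(a,b)$. By (AH2), the Hodge isometry $T(\Ino(E_a, E_b)) \cong T(E_a \times E_b)$
is Galois equivariant up to a character $\epsilon$ with values in $\{\pm 1\}$.
The involution $y \mapsto -y$ acts by $-1$ on the transcendental lattice of the Inose surface.
Let $X$ be the quadratic twist of the elliptic fibration by $\epsilon$.
Then $T(X) \cong T(E_a \times E_b)$ equivariantly.
In particular $G_\bQ$ acts trivially on the discriminant group of $T(X)$, and hence on that of $\NS(X_{\Qb})$.

The zero section and the components of the two $\rII^*$ fibers are defined over $\bQ$, and they span $U \oplus E_8^2$.
As the Picard number is $19$, we have
\begin{equation} \label{eq:NS}
 \NS(X_{\Qb}) = U \oplus E_8^2 \oplus \bZ v, \qquad v^2 = -2n,\quad n \geq 1,
\end{equation}
and each element of $G_\bQ$ sends $v$ to $\pm v$.
If $n > 1$ the sign is $+$, because the action on the discriminant group $\bZ/2n$ is trivial.
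If $n = 1$ the sign is $+$, because exactly one of $\pm v$ is effective.
Therefore
\begin{equation} \label{eq:H2}
 H^2_\et(X_{\Qb}, \bQ_l(1)) \cong \bQ_l^{19} \oplus \fs_l
\end{equation}
for all $l$.
This representation is unipotent at $p$ (for $l \neq p$) and unramified outside $pl$.
This proves part (2).

\medskip

Step (4).
Suppose that one of these surfaces $X$ extends to a smooth proper algebraic space over $\bZ_2$.
The special fiber $Y$ is a K3 surface over $\bF_2$.
For odd $l$, smooth and proper base change identifies the $l$-adic cohomology of $X$ and $Y$ as $D_2$-modules,
compatibly with specialization of line bundles (see \cite{LM} for algebraic spaces).
By \eqref{eq:NS}, $\NS(Y_{\overline\bF_2})$ contains a copy of $U \oplus E_8^2$ fixed by the Frobenius.

By \eqref{eq:H2}, the Frobenius has eigenvalues $1$ (twenty times), $\alpha/\beta$ and $\beta/\alpha$,
where $\alpha$ and $\beta$ are its eigenvalues on $\Lambda_l$.
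If $p = 11$, then $\alpha, \beta = -1 \pm \sqrt{-1}$, and $\alpha/\beta$ has order $4$.
If $p = 19$, then $\alpha, \beta = \pm\sqrt{-2}$, and $\alpha/\beta = -1$.
Both cases contradict Lemma~\ref{lem:F2}.
This completes the proof of Theorem~\ref{thm:six}. \qed

\section{Two Kummer surfaces} \label{sec:examples}

\begin{proof}[Proof of Theorem~{\rm \ref{thm:17}}]
Theorem~\ref{thm:six} excludes every prime $p \leq 19$ other than $17$.
For $p = 17$, take the elliptic curve
\[
 E \colon y^2 + xy + y = x^3 - x^2 - 6x - 4 .
\]
It has discriminant $17^2$ and $c_4 = 273$, so its reduction is multiplicative at $17$ and good elsewhere.
It is ordinary at $2$, because $c_4$ is odd.
Its $2$-division polynomial is
\[
 4x^3 - 3x^2 - 22x - 15 = (x+1)(x-3)(4x+5),
\]
so all points of $E[2]$ are rational.
By Theorem~\ref{thm:Kummer}, the surface $\Km(E \times E)$ has good reduction at every prime other than $17$.
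Its second cohomology is $\bigwedge^2 H^1_\et((E \times E)_{\Qb}, \bQ_l) \oplus \bQ_l(-1)^{16}$,
on which $I_{17}$ acts unipotently for $l \neq 17$.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm \ref{thm:tame}}]
The first assertion follows from Theorem~\ref{thm:descent} and Theorem~\ref{thm:AV}~(3).
For the second, take
\[
 E \colon y^2 + xy = x^3 - x^2 - 2x - 1 ,
\]
which has discriminant $-7^3$ and is ordinary at $2$.
Its $2$-division polynomial is $(x-2)(4x^2 + 5x + 2)$.
So $\bQ(E[2]) = \bQ(\sqrt{-7})$, and $2$ splits in this field.
By Theorem~\ref{thm:Kummer}, the surface $\Km(E \times E)$ has good reduction at every prime other than $7$.
An elliptic curve is tame at every prime $\geq 5$,
and the sixteen exceptional curves are defined over $\bQ(\sqrt{-7})$.
Hence the surface is tame at $7$.
\end{proof}

\begin{remark}
The local models supplied by Theorem~\ref{thm:Kummer} are schemes,
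while the non-existence statements allow algebraic spaces.
So Theorems \ref{thm:17} and \ref{thm:tame} hold for either definition of good reduction.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Abrashkin90} V.~Abrashkin,
\emph{Modular representations of the Galois group of a local field, and a generalization of the Shafarevich conjecture},
Math. USSR Izv. \textbf{35} (1990).

\bibitem{Abrashkin13} V.~Abrashkin,
\emph{Projective varieties with bad semi-stable reduction at $3$ only},
Doc. Math. \textbf{18} (2013).

\bibitem{Andre} Y.~Andr\'e,
\emph{On the Shafarevich and Tate conjectures for hyperk\"ahler varieties},
Math. Ann. \textbf{305} (1996).

\bibitem{BK} A.~Brumer and K.~Kramer,
\emph{Non-existence of certain semistable abelian varieties},
Manuscripta Math. \textbf{106} (2001).

\bibitem{Calegari} F.~Calegari,
\emph{Semistable abelian varieties over $\bQ$},
Manuscripta Math. \textbf{113} (2004).

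\bibitem{CG} F.~Campagna and P.~Goodman,
\emph{Semistable abelian varieties over $\bQ$ with bad reduction at $19$ only: an overview of the Fontaine--Schoof strategy},
arXiv:2510.12625.

\bibitem{CLL} B.~Chiarellotto, C.~Lazda and C.~Liedtke,
\emph{A N\'eron--Ogg--Shafarevich criterion for K3 surfaces},
Proc. Lond. Math. Soc. \textbf{119} (2019).

\bibitem{Conrad} B.~Conrad,
\emph{Lifting global representations with local properties}, preprint (2011).

\bibitem{Cremona} J.~E.~Cremona,
\emph{Algorithms for modular elliptic curves}, 2nd ed., Cambridge Univ. Press, 1997.

\bibitem{DeligneK3} P.~Deligne,
\emph{La conjecture de Weil pour les surfaces K3},
Invent. Math. \textbf{15} (1972).

\bibitem{DMOS} P.~Deligne, J.~S.~Milne, A.~Ogus and K.-y.~Shih,
\emph{Hodge cycles, motives, and Shimura varieties},
Lecture Notes in Math. 900, Springer, 1982.

\bibitem{Faltings} G.~Faltings,
\emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern},
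Invent. Math. \textbf{73} (1983).

\bibitem{Fontaine} J.-M.~Fontaine,
\emph{Sch\'emas propres et lisses sur $\bZ$},
Proceedings of the Indo-French Conference on Geometry (Bombay, 1989), Hindustan Book Agency, 1993.

\bibitem{SGA7} A.~Grothendieck,
\emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique} (SGA 7 I),
Lecture Notes in Math. 288, Springer, 1972.

\bibitem{IIK} K.~Ito, T.~Ito and T.~Koshikawa,
\emph{CM liftings of K3 surfaces over finite fields and their applications to the Tate conjecture},
Forum Math. Sigma \textbf{9} (2021).

\bibitem{KMP} W.~Kim and K.~Madapusi Pera,
\emph{$2$-adic integral canonical models},
Forum Math. Sigma \textbf{4} (2016).

\bibitem{KK} A.~Kumar and M.~Kuwata,
\emph{Elliptic K3 surfaces associated with the product of two elliptic curves: Mordell--Weil lattices and their fields of definition},
Nagoya Math. J. \textbf{228} (2017).

\bibitem{LS} C.~D.~Lazda and A.~N.~Skorobogatov,
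\emph{Reduction of Kummer surfaces modulo $2$ in the non-supersingular case},
\'Epijournal G\'eom. Alg\'ebrique \textbf{7} (2023).

\bibitem{LM} C.~Liedtke and Y.~Matsumoto,
\emph{Good reduction of K3 surfaces},
Compos. Math. \textbf{154} (2018).

\bibitem{Matsumoto} Y.~Matsumoto,
\emph{On good reduction of some K3 surfaces related to abelian surfaces},
Tohoku Math. J. \textbf{67} (2015); arXiv:1202.2421.

\bibitem{Morrison} D.~R.~Morrison,
\emph{On K3 surfaces with large Picard number},
Invent. Math. \textbf{75} (1984).

\bibitem{Patrikis} S.~Patrikis,
\emph{Variations on a theorem of Tate},
Mem. Amer. Math. Soc. \textbf{258} (2019).

\bibitem{Ribet} K.~A.~Ribet,
\emph{Abelian varieties over $\bQ$ and modular forms},
arXiv:alg-geom/9208002.

\bibitem{RS} A.~N.~Rudakov and I.~R.~\v Safarevi\v c,
\emph{Surfaces of type K3 over fields of finite characteristic},
J. Soviet Math. \textbf{22} (1983).

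\bibitem{Schoof} R.~Schoof,
\emph{Abelian varieties over $\bQ$ with bad reduction in one prime only},
Compos. Math. \textbf{141} (2005).

\bibitem{Serre} J.-P.~Serre,
\emph{Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques},
Invent. Math. \textbf{15} (1972).

\bibitem{She} Y.~She,
\emph{The unpolarized Shafarevich conjecture for K3 surfaces},
arXiv:1705.09038.

\bibitem{Shioda} T.~Shioda,
\emph{Kummer sandwich theorem of certain elliptic K3 surfaces},
Proc. Japan Acad. Ser. A \textbf{82} (2006).

\bibitem{SI} T.~Shioda and H.~Inose,
\emph{On singular K3 surfaces},
Complex analysis and algebraic geometry, Iwanami Shoten, 1977.

\bibitem{Takamatsu} T.~Takamatsu,
\emph{On a cohomological generalization of the Shafarevich conjecture for K3 surfaces},
Algebra Number Theory \textbf{14} (2020).

\end{thebibliography}

\end{document}
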